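\documentclass[oneside,reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\F{\mathcal{F}}
\def\E{\mathcal{E}}
\def\M{\mathcal{M}_{\mathrm{inv}}(T)}
\def\vep{\varepsilon}
\def\SL{\mathrm{SL}(2,\R)}
\def\GL{\mathrm{GL}(d,\R)}

\begin{document}

\title[Entropy and the discontinuity of Lyapunov exponents]{Entropy controls the discontinuity of Lyapunov exponents for almost every linear cocycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
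Lyapunov exponents of linear cocycles can depend discontinuously on the invariant measure. We prove that, for almost every cocycle over a subshift of finite type, such jumps are controlled by jumps of entropy. In every monotone family of fiber-bunched or locally constant $\SL$-cocycles, for almost every parameter, entropy minus the Lyapunov exponent is upper semicontinuous on the whole space of invariant measures. The coefficient one is optimal. In any dimension and without bunching, prevalent H\"older cocycles satisfy an analogue of the Buzzi--Crovisier--Sarig inequality. As applications, we obtain equilibrium states for negative parameters down to $-1$, we prove that almost every pair of a hyperbolic and an elliptic matrix resists impurities, settling a problem of Bochi and Fayad, and we prove the Schr\"odinger version of Simon's subshift conjecture for all uniquely ergodic subshifts of zero entropy.
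\end{abstract}

\maketitle

\section{Introduction}

Multifractal analysis measures the sets on which an asymptotic quantity takes a prescribed value, and it does so by solving optimization problems over invariant measures. For the Birkhoff averages of a continuous function $\phi$ over a subshift of finite type $(\Sigma,T)$, one maximizes $h_\mu+q\int\phi\,d\mu$, where $h_\mu$ is the entropy of $\mu$. This functional is upper semicontinuous on the compact space $\M$ of invariant probability measures. Hence maximizers exist, and limits of almost maximizers are maximizers.

\smallskip
Consider now a continuous cocycle $\A:\Sigma\to\GL$, with products $\A^n(x)=\A(T^{n-1}x)\cdots\A(x)$. Let $\vec\chi(\mu)=(\chi_1(\mu),\dots,\chi_d(\mu))$ be its integrated Lyapunov exponents in decreasing order. Let $E(\vec\alpha)$ be the set of points at which the singular values of $\A^n(x)$ grow at the exponential rates $\vec\alpha\in\R^d$. For fiber-bunched cocycles that are typical in the sense of Bonatti and Viana \cite{BoV}, Mohammadpour and Varandas \cite[Theorems A and B]{MV} proved that
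\begin{equation}\label{eq:MV}
h_{\rm top}(E(\vec\alpha))=\inf_{q\in\R^d}\big\{P(q)-\langle q,\vec\alpha\rangle\big\}=\sup\big\{h_\mu:\vec\chi(\mu)=\vec\alpha\big\}
\end{equation}
for $\vec\alpha$ in the interior of the Lyapunov spectrum, where the pressure satisfies
\begin{equation}\label{eq:P}
P(q)=\sup\big\{h_\mu+\langle q,\vec\chi(\mu)\rangle:\mu\in\M\big\}.
\end{equation}
The functional in \eqref{eq:P} is upper semicontinuous when $q_1\ge\dots\ge q_d$, but \eqref{eq:MV} needs the other values of $q$ too. For those, without domination, maximizers have been found for small negative powers of the norm \cite{Rush,MV2} and in particular examples \cite{MQ}.

\smallskip
The obstruction is that exponents can collapse. If $H=\mathrm{diag}(2,1/2)$ and $R$ is a quarter turn, then $H^nRH^nR=-\mathrm{Id}$. The corresponding periodic measures have exponent zero, and they converge to a measure with exponent $\log2$. The continuity theorems of \cite{BV,BBB,AEV} avoid such sequences by restricting to Bernoulli measures or to measures with local product structure. A theorem that allows arbitrary ergodic measures is due to Buzzi, Crovisier and Sarig \cite{BCS}. For the derivative of a $C^\infty$ surface diffeomorphism, if ergodic measures $\nu_n$ converge to an ergodic measure $\mu$ of positive entropy and the limits below exist, then
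\begin{equation}\label{eq:BCS}
\frac{\lim h_{\nu_n}}{h_\mu}\le\frac{\lim\chi_1(\nu_n)}{\chi_1(\mu)}.
\end{equation}
Their proof relies on Yomdin theory, which ties the derivative to the entropy. An abstract cocycle has no such tie with the base dynamics.

\smallskip
One may still hope that the example above is an accident. This is already a well-known problem when the limit measure sits on a fixed point. A pair formed by a hyperbolic matrix $H$ and an elliptic matrix $R$ is said to \emph{resist impurities} if all products in which $R$ has small enough frequency grow at a uniform exponential rate. The question whether such pairs exist goes back to Bochi and Fayad \cite{BF}, and it was taken up by Bochi and Morris \cite[Section 7]{BM} in their study of the lower spectral radius. For almost every $R$, Fayad and Krikorian \cite{FK} obtained uniform growth for products of length $n$ with at most $n^{\gamma}$ factors $R$, where $\gamma<1/2$. Avila and Roblin \cite{AR} improved this to $o(n/(\log n\log\log n))$. We know of no result for positive frequency.

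\smallskip
Here we prove a law that covers all invariant measures at once. For almost every member of a monotone family of $\SL$-cocycles,
\[
\mu\longmapsto h_\mu-\chi_1(\mu)\quad\text{is upper semicontinuous on }\M
\]
(Theorem~\ref{thmA}). Thus each unit of exponent lost by the approximating measures costs them a unit of entropy, and this rate is sharp. It follows that the exponent is continuous at every ergodic measure with $h_\mu<\chi_1(\mu)$ (Theorem~\ref{thmB}). In any dimension, and with no bunching, we prove a counterpart of \eqref{eq:BCS} for prevalent H\"older cocycles (Theorem~\ref{thmC}). We then apply these results to \eqref{eq:MV} and \eqref{eq:P}, to the Bochi--Fayad problem, and to Schr\"odinger operators (Theorems~\ref{thmD}--\ref{thmF}).

\smallskip
A loss of exponent is caused by \emph{folds}, which are places where the norm of a product is smaller by a factor $e^{-L}$ than the product of the norms of its two parts. A given word has such a fold only on a set of parameters of size about $e^{-L}$. The difficulty is that a long word has many nested folds of all depths, and all of them depend on one parameter, so their probabilities do not multiply. We reveal the parameter a few digits at a time, and we regard a deep fold as a chain of nested windows, each of which predicts the next group of digits. A generating function then adds up the entropy costs over all places and all depths (Proposition~\ref{prop:count}). This is the main new step.

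\smallskip
Other ingredients are borrowed. The estimate for a single fold is a Wegner-type bound, and the use of monotonicity behind it is classical; see \cite{AB,AK,GK}. We treat all invariant measures simultaneously by comparing them with countably many Markov measures. This idea comes from universal coding, and it was used in dimension theory by B\'ar\'any, Simon and \'Spiewak \cite{BSS}; see also \cite{BaM}. The prominence of a peak is the usual notion from persistent homology, and Lemma~\ref{lem:repeat} is a copying argument in the style of Ornstein and Weiss \cite{OW}.

\smallskip
The results are stated in Section~\ref{sec:statements}, and Section~\ref{sec:prel} fixes notation. Section~\ref{sec:count} contains the counting argument and Section~\ref{sec:two} the geometry of folds in dimension two. Theorems~\ref{thmA} and~\ref{thmB} are proved in Section~\ref{sec:AB}, Theorem~\ref{thmC} in Section~\ref{sec:C}, and the applications in Section~\ref{sec:app}.

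\section{Statement of the main results}\label{sec:statements}

\subsection{Setting}
Throughout, $(\Sigma,T)$ is a topologically mixing two-sided subshift of finite type, with distance $2^{-\min\{|i|:x_i\ne y_i\}}$, and $\M$ carries the weak$^*$ topology. We write $x|_n=x_0\dots x_{n-1}$, and $[w]$ for the cylinder of a word $w$. A cocycle is \emph{one-step} if it depends only on $x_0$. An $\alpha$-H\"older cocycle is \emph{fiber-bunched} if $\|\A(x)\|\|\A(x)^{-1}\|<2^\alpha$ for all $x$. The rotation by the angle $\theta$ is denoted by $R_\theta$.

\begin{defn}\label{def:monotone}
Let $\A_s:\Sigma\to\SL$ be a family of cocycles, with $s$ in a compact interval, such that $\A_s(x)$ and $\partial_s\A_s(x)$ are jointly continuous. We call it a \emph{monotone family} if:
\begin{itemize}
\item[(M)] $\partial_s\arg(\A_s(x)v)\ge0$ and $\partial_s\arg(\A_s^2(x)v)>0$ for all $s$, $x$ and $v\neq0$;
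\item[(D)] there is $D$ such that $\|\A_s^n(x)\|\le D\|\A_s^n(y)\|$ for all $s$ and $n$, whenever $x|_n=y|_n$.
\end{itemize}
We denote by $\lambda_s(\mu)$ the top exponent of $\A_s$ with respect to $\mu$.
\end{defn}

The main example is $\A_\theta=R_\theta\A$, where $\A$ is any locally constant or fiber-bunched $\SL$-cocycle. In the second case (D) is the usual bounded distortion estimate \cite[Lemma 3.10]{Park}. It is uniform in $\theta$ because the bounds on the holonomies depend only on $\sup\|\A\|$ and on the H\"older and bunching constants, which the rotation leaves unchanged.

\subsection{General statements}

\begin{maintheorem}\label{thmA}
Let $(\A_s)$ be a monotone family and let $0<\tau\le1$. Let $\E_\tau$ be the set of parameters $s$ for which
\[
\mu\longmapsto h_\mu-\tau\lambda_s(\mu)
\]
is not upper semicontinuous on $\M$. Then $\E_\tau$ has zero $\tau$-dimensional Hausdorff measure. In particular, $h_\mu-\lambda_s(\mu)$ is upper semicontinuous for Lebesgue almost every $s$.
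\end{maintheorem}

No irreducibility is assumed, and the measures need not be ergodic. By Fubini's theorem, the case $\tau=1$ holds for almost every tuple of matrices in $\SL$. For each $\tau>1$, semicontinuity fails on an open set of tuples (Proposition~\ref{prop:sharp}). Also, full measure cannot be replaced by a Baire generic condition (Remark~\ref{rem:baire}).

\begin{maintheorem}\label{thmB}
Let $(\A_s)$ be a monotone family.
\begin{enumerate}
\item If $s\notin\E_\tau$, then $\lambda_s:\M\to\R$ is continuous at every ergodic measure $\mu$ with $h_\mu<\tau\lambda_s(\mu)$.
\item For all $s$ outside a set of Hausdorff dimension zero, if $\nu_n\to\mu$ and $h_{\nu_n}\to h_\mu$, then $\lambda_s(\nu_n)\to\lambda_s(\mu)$. In particular, $\lambda_s$ is continuous at every measure of zero entropy.
\end{enumerate}
\end{maintheorem}

In higher dimensions we replace monotone families by prevalence \cite{HSY}. We say that a property holds for a \emph{prevalent} $\alpha$-H\"older cocycle if there is a compactly supported probability measure on $C^\alpha(\Sigma,\R^{d\times d})$ such that, for every $\A_0$ in this space and almost every $X$, the map $\A_0+X$ has the property whenever it takes values in $\GL$.

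\begin{maintheorem}\label{thmC}
Let $d\ge2$ and $\alpha>0$. For a prevalent $\alpha$-H\"older cocycle $\A:\Sigma\to\GL$ there is $C>0$ such that
\[
h_\mu\cdot\limsup_{n\to\infty}\|\vec\chi(\nu_n)-\vec\chi(\mu)\|\le C\Big(h_\mu-\liminf_{n\to\infty}h_{\nu_n}\Big)
\]
for every ergodic $\mu$ and every sequence $\nu_n\to\mu$ in $\M$. In particular, if $h_{\nu_n}\to h_\mu>0$, then all the Lyapunov exponents converge.
\end{maintheorem}

Unlike Theorem~\ref{thmA}, this result gives no sharp constant, and it says nothing at measures of zero entropy.

\subsection{Applications}
We begin with the variational problems of the introduction.

\begin{maintheorem}\label{thmD}
Let $\A:\Sigma\to\mathrm{GL}(2,\R)$ be fiber-bunched or locally constant, with $\det\A>0$. For almost every $\theta$, the cocycle $R_\theta\A$ has the following properties.
\begin{enumerate}
\item For every continuous $\phi:\Sigma\to\R$ and every $q\in\R^2$ with $q_1-q_2\ge-1$, the functional $h_\mu+\int\phi\,d\mu+\langle q,\vec\chi(\mu)\rangle$ is upper semicontinuous and has an ergodic maximizer.
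\item Suppose that \eqref{eq:MV} holds at $\vec\alpha$, with $P$ given by \eqref{eq:P}, and that its infimum is attained at some $q$ with $q_1-q_2>-1$. Then its supremum is attained. If $P$ is differentiable at $q$, then $E(\vec\alpha)$ carries an ergodic measure of entropy $h_{\rm top}(E(\vec\alpha))$.
\end{enumerate}
\end{maintheorem}

The next theorem solves the Bochi--Fayad problem, with the optimal growth rate.

\begin{maintheorem}\label{thmE}
Let $H,B\in\SL$, where $H$ has spectral radius $\rho>1$. For all $\theta$ outside a set of Hausdorff dimension zero, the matrix $R=R_\theta B$ has the following property. For every $\vep>0$ there is $\delta>0$ such that every product of $n$ matrices from $\{H,R\}$ with at most $\delta n$ factors $R$ has spectral radius at least $\rho^{(1-\vep)n}$. In particular, this holds for almost every $R\in\SL$.
\end{maintheorem}

Finally, let $V\subset\R$ be finite and let $X\subset V^\Z$ be an arbitrary subshift. Denote by $\sigma(X)$ the union over $x\in X$ of the spectra of the operators
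\[
(H_x\psi)_n=\psi_{n+1}+\psi_{n-1}+x_n\psi_n\quad\text{on }\ell^2(\Z).
\]
Let $L(\mu,E)$ be the exponent of the transfer matrices at the energy $E$. The Schr\"odinger version of Simon's subshift conjecture asserts that $\sigma(X)$ has zero Lebesgue measure when $X$ is minimal and aperiodic. Damanik and Lenz \cite{DL}, building on \cite{Lenz}, proved this under Boshernitzan's condition. Avila, Damanik and Zhang \cite{ADZ} showed that it is false in general.

\begin{maintheorem}\label{thmF}
For Lebesgue almost every $E\in\sigma(X)$ there is an ergodic measure $\mu$ on $X$ with $L(\mu,E)\le h_\mu$. Consequently, if $X$ has zero topological entropy, no periodic points and at most countably many ergodic measures, then $\sigma(X)$ has zero Lebesgue measure.
\end{maintheorem}

This covers every strictly ergodic aperiodic subshift of zero entropy, with no assumption on its rate of complexity or on the frequencies of its words.

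\section{Preliminaries}\label{sec:prel}

Intervals of positions are intervals of integers, and $w_J$ is the subword of $w$ on the interval $J$. The letters $C$ and $c$ denote positive constants that may change from line to line.

\subsection{Entropy and Markov measures}
Let $H_N(\nu)=-\sum_{|w|=N}\nu[w]\log\nu[w]$. Jensen's inequality gives, for any real numbers $t_w$,
\begin{equation}\label{eq:gibbs}
H_N(\nu)+\sum_{|w|=N}\nu[w]\,t_w\le\log\sum_{|w|=N}e^{t_w}.
\end{equation}
Let $\mathcal Q$ be the countable set of stationary finite-step Markov measures on the full shift whose transition probabilities are positive and rational. For $Q\in\mathcal Q$, the function $\varphi_Q(x)=-\log Q(x_0\mid x_{-1},x_{-2},\dots)$ is locally constant, and there is $C_Q\ge1$ with
\begin{equation}\label{eq:markov}
\Big|\log Q[x|_n]+\sum_{j=0}^{n-1}\varphi_Q(T^jx)\Big|\le C_Q,\qquad Q[uu']\le C_Q\,Q[u]\,Q[u'].
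\end{equation}
Approximating the finite-step conditional probabilities of $\mu\in\M$ shows that
\begin{equation}\label{eq:inf}
h_\mu=\inf_{Q\in\mathcal Q}\int\varphi_Q\,d\mu .
\end{equation}

\subsection{Sums over long intervals}
Ergodicity will be used through the following lemma.

\begin{lem}\label{lem:erg}
Let $\mu$ be ergodic, let $f$ be a continuous vector-valued function with $\int f\,d\mu=0$, and let $\vep>0$. There are $\ell\ge1$ and a continuous $F\ge0$ with $\int F\,d\mu<\vep$ such that
$|\sum_{j\in J}f(T^jx)|\le\sum_{j\in J}F(T^jx)$
for all $x$ and all intervals $J$ with $|J|\ge\ell$.
\end{lem}

\begin{proof}
Choose $n$ so that $f_n=\frac1n\sum_{j<n}f\circ T^j$ satisfies $\int|f_n|\,d\mu<\vep/2$. The sums of $f$ and of $f_n$ over an interval differ by at most $2n\|f\|_\infty$. Take $F=|f_n|+\vep/2$ and $\ell\ge4n\|f\|_\infty/\vep$.
\end{proof}

\subsection{Folds}
Let $\A$ be a continuous cocycle with top exponent $\lambda$. The functions $\lambda^{(n)}(\nu)=\frac1n\int\log\|\A^n\|\,d\nu$ are continuous, and $\lambda=\lim_n\lambda^{(n)}=\inf_n\lambda^{(n)}$. Hence $\lambda$ is upper semicontinuous. When the point $x$ is understood, we write $\A[r,t]=\A^{t-r}(T^rx)$.

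\begin{defn}
The interval $[r,t)$ is \emph{$L$-folded} along $x$ if there is a \emph{junction} $p$, with $r<p<t$, such that
\[
\|\A[p,t]\|\,\|\A[r,p]\|\ge e^L\,\|\A[r,t]\|.
\]
A word $w$ is \emph{$L$-folded} if $[0,|w|)$ is $L$-folded along some $x\in[w]$.
\end{defn}

If $\|\A^{\pm1}\|\le K$ with $K>1$, then an $L$-folded interval has length at least $L/(2\log K)$.

\section{Counting words with nested windows}\label{sec:count}

No cocycle appears in this section. Let $(\Omega,\mathbf P)$ be a probability space with a filtration $(\F_k)_{k\ge0}$. Suppose that for each $k\ge1$ and each nonempty word $w$ we are given an $\F_k$-measurable random variable $g_k(w)\ge0$. Suppose also that, for some constant $C_0\ge1$,
\begin{equation}\label{eq:hyp}
\mathbf E\big[g_k(w)\mid\F_{k-1}\big]\le C_0|w|^3,\qquad g_k(w)=0\ \text{ if }|w|<k^2/C_0 .
\end{equation}
In our applications $g_k(w)$ is the indicator of an unlikely fold, divided by roughly its probability. We set $g_k(w)=0$ for inadmissible words.

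\begin{defn}
A \emph{marking} of a word $w$ is a finite set $\mathcal W$ of pairs $(J,k)$, where the \emph{window} $J$ is a nonempty interval of positions of $w$ and $k\ge1$ is its \emph{level}. We require that any two distinct pairs $(J,k)$ and $(J',k')$ with $k\le k'$ satisfy either $J\cap J'=\emptyset$, or $J\subset J'$ and $k<k'$.
\end{defn}

Taking the maximum over all markings whose levels are at least $k_0$, including the empty one, put
\[
\Gamma_{k_0}(w)=\max_{\mathcal W}\sum_{(J,k)\in\mathcal W}\log g_k(w_J)\ge0,\qquad
\Gamma_{k_0}(\nu)=\limsup_{N\to\infty}\frac1N\int\Gamma_{k_0}(x|_N)\,d\nu(x).
\]

\begin{prop}\label{prop:count}
Almost surely the following holds. For every $\mu\in\M$ and $\vep>0$ there is a neighborhood $\mathcal V$ of $\mu$ such that, for all large $k_0$,
\[
h_\nu+\Gamma_{k_0}(\nu)\le h_\mu+\vep\qquad\text{for every }\nu\in\mathcal V .
\]
\end{prop}

\begin{proof}
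Fix $Q\in\mathcal Q$ and rational numbers $\vep,\gamma>0$, and put
\[
\bar g_k(w)=\frac{\gamma^2\,g_k(w)}{C_0\,k^4\,|w|^3}.
\]
The ends of the windows of a marking $\mathcal W$ cut $w$ into at most $2\#\mathcal W+1$ nonempty pieces $u$. Give the marked word the weight
\[
\mathrm{wt}(w,\mathcal W)=e^{-\vep|w|}\prod_uQ[u]\prod_{(J,k)\in\mathcal W}\bar g_k(w_J).
\]
The empty word has weight one. Let $G_k$ be the total weight of all marked words over the alphabet whose levels are at most $k$. It is $\F_k$-measurable, and $G_0=(1-e^{-\vep})^{-1}$. Let $W_k$ be the sum of $\mathrm{wt}(w,\mathcal W)\,\bar g_k(w)$ over all nonempty marked words whose levels are at most $k-1$.

A marked word with levels at most $k$ splits uniquely into its $j\ge0$ windows of level $k$ and the $j+1$ gaps around them, which may be empty. Each window of lower level lies in one of these parts, and the weight is multiplicative. Therefore
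\begin{equation}\label{eq:rec}
G_k=\sum_{j\ge0}G_{k-1}^{\,j+1}W_k^{\,j}.
\end{equation}
By \eqref{eq:hyp}, $\mathbf E[W_k\mid\F_{k-1}]\le\gamma^2k^{-4}G_{k-1}$. By Markov's inequality, with probability at least $1-2\gamma$ we have $W_k\le\gamma k^{-2}G_{k-1}$ for all $k$.

Assume this, and assume $\gamma\le(8G_0^2)^{-1}$. If $G_0,\dots,G_{k-1}\le2G_0$, then $G_{j-1}W_j\le1/2$ for $j\le k$. So \eqref{eq:rec} gives $G_j^{-1}=G_{j-1}^{-1}-W_j$ for these $j$, and
\[
\frac1{G_k}\ge\frac1{G_0}-2\gamma G_0\sum_{j\ge1}j^{-2}\ge\frac1{2G_0}.
\]
By induction, $G_k\le2G_0$ for all $k$. Since $\gamma$ can be arbitrarily small, almost surely the following holds: for every $Q$ and every rational $\vep$ there is $\gamma>0$ for which the total weight of all marked words is at most $2G_0$. Fix such an outcome.

Let $\mathcal W$ realize $\Gamma_{k_0}(w)$. Its windows of level $k$ are disjoint and have length at least $k^2/C_0$. By \eqref{eq:markov}, there is $C=C(Q,\gamma,C_0)$ with
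\[
\log\mathrm{wt}(w,\mathcal W)\ge\log Q[w]-\vep|w|+\Gamma_{k_0}(w)-C\sum_{(J,k)\in\mathcal W}\log(2|J|).
\]
Since $\sum_kk^{-2}\log k<\infty$, for large $k_0$ we have
\[
C\sum_{(J,k)\in\mathcal W}\log(2|J|)\le C|w|\sum_{k\ge k_0}\ \sup_{\ell\ge k^2/C_0}\frac{\log(2\ell)}{\ell}\le\vep|w|.
\]
Hence $\sum_{|w|=N}Q[w]e^{\Gamma_{k_0}(w)}\le2G_0e^{2\vep N}$ for all $N$. By \eqref{eq:gibbs} and \eqref{eq:markov},
\[
h_\nu+\Gamma_{k_0}(\nu)\le\int\varphi_Q\,d\nu+2\vep\qquad\text{for every }\nu\in\M .
\]
Given $\mu$, use \eqref{eq:inf} to choose $Q$ so that the open set $\mathcal V=\{\nu:\int\varphi_Q\,d\nu<h_\mu+\vep\}$ contains $\mu$. This proves the statement with $3\vep$ in place of $\vep$.
\end{proof}

\section{Folds in dimension two}\label{sec:two}

\subsection{Parameters at which a word is folded}

\begin{lem}\label{lem:wegner}
For a monotone family there is $C$ such that, for every $L\ge C$ and every word $w$, the parameters at which $w$ is $L$-folded are covered by $C|w|^2$ intervals of length $e^{-L}$.
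\end{lem}

\begin{proof}
Put $n=|w|$. By (D), at the cost of replacing $L$ by $L-3\log D$, we may fix one point $x\in[w]$. We also fix the junction $p$, for which there are fewer than $n$ choices. Write $M_1=\A_s[0,p]$ and $M_2=\A_s[p,n]$. Since $\|M_2\|\|M_1\|\le\|M_1\|^2\|M_2M_1\|$ and $L$ is large, we may assume $p\ge2$.

At a parameter where the fold occurs, choose standard basis vectors $e,e'$ with $|M_1e|\ge\|M_1\|/\sqrt2$ and $|M_2^{-1}e'|\ge\|M_2\|/\sqrt2$. Let $\vartheta(s)$ be a continuous determination of $\arg(M_1e)-\arg(M_2^{-1}e')$. At that parameter,
\begin{equation}\label{eq:sin}
|\sin\vartheta(s)|=\frac{|\det(M_2M_1e,e')|}{|M_1e|\,|M_2^{-1}e'|}\le2e^{-L}.
\end{equation}
Matrices in $\SL$ act on directions preserving the orientation. So (M) and the chain rule give $\partial_s\arg(M_1e)\ge c$ and $\partial_s\arg(M_2^{-1}e')\le0$. Thus $\vartheta'\ge c$.

The action of each factor lifts to an increasing map of $\R$ that commutes with translation by $\pi$. As $s$ crosses the parameter interval, this lift moves by at most $K\pi$, for a fixed integer $K$. By induction, a composition of $m$ factors moves by at most $mK\pi$, and the same is true for inverses. So $\vartheta$ increases by at most $nK\pi$ in total. For each of the four pairs $(e,e')$, inequality \eqref{eq:sin} therefore holds on at most $Cn$ intervals, each of length at most $Ce^{-L}$.
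\end{proof}

\subsection{Excursions and prominence}
Let $\A:\Sigma\to\SL$ be continuous, and fix $\beta\ge1$ with $\|\A\|\le e^\beta$. Fix $x\in\Sigma$ and $N\ge1$. For each $m$, the unit vectors $v$ with $|\A^m(x)v|<1/(2N)$ fill at most a fraction $1/(2N)$ of the circle. So we can choose a unit vector $v$ such that
\[
b(m)=\log|\A^m(x)v|\qquad(0\le m\le N)
\]
satisfies $b\ge-\log(2N)$. Note that $b(0)=0$ and $|b(m+1)-b(m)|\le\beta$.

In the positively oriented orthonormal frames whose first vectors point along $\A^m(x)v$, the cocycle is upper triangular. The diagonal entries of $\A[r,t]$ are $e^{\pm(b(t)-b(r))}$. Its remaining entry is at most $e^\beta\sum_{m=r}^{t-1}e^{b(t)-b(m+1)}e^{b(r)-b(m)}$ in modulus. Hence
\begin{equation}\label{eq:tri}
\log\|\A[r,t]\|\le b(r)+b(t)-2\min_{r\le m\le t}b(m)+\log\big(C(t-r)\big).
\end{equation}

An \emph{excursion above} $y\in\R$ is an interval $[r,t)\subset[0,N)$ such that $t\ge r+2$, $b(r)\le y$, $b(t)\le y$, and $b(m)>y$ for $r<m<t$. Its \emph{summit} is the first time in it at which $b$ is maximal. The \emph{prominence} $\pi(p)$ of a time $p$ is the largest $a$ such that $p$ is the summit of an excursion above $b(p)-a$. We put $\pi(p)=0$ if there is no such $a$. For every $0<a\le\pi(p)$, the time $p$ is the summit of exactly one excursion above $b(p)-a$, which we call $J(p,a)$.

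\begin{lem}\label{lem:exc}
\begin{enumerate}
\item Two excursions are nested or disjoint. If $J(p,a)\subset J(p',a')$ and $p\ne p'$, then $a<a'$.
\item The interval $J(p,a)$ is $(2a-\log2)$-folded along $x$.
\item Every excursion $[r,t)$ satisfies $\|\A[r,t]\|\le C(t-r)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that an excursion above $y$ and an excursion above $y'\le y$ share a position $j$. One of the times $j$ and $j+1$ lies strictly between the ends of the first. There $b>y\ge y'$, so this time also lies strictly between the ends of the second. It follows that the first excursion is contained in the second. If $J(p,a)\subset J(p',a')$ and the summits differ, then the inclusion is strict, and so $b(p)-a>b(p')-a'$. Since $b(p)\le b(p')$, we get $a<a'$.

(2) Let $J(p,a)=[r,t)$, $M_1=\A[r,p]$ and $M_2=\A[p,t]$. Let $u$ be the unit vector along $\A^p(x)v$. Then $|M_1^{-1}u|\le e^{-a}$ and $|M_2u|\le e^{-a}$, so both matrices have norm at least $e^a$. In $\SL$ one has $|M_1^{\top}u^\perp|=|M_1^{-1}u|$. Inserting $\mathrm{Id}=uu^\top+u^\perp(u^\perp)^\top$ between the two factors gives
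\[
\|M_2M_1\|\le e^{-a}\|M_1\|+e^{-a}\|M_2\|\le2e^{-2a}\|M_1\|\|M_2\|.
\]

(3) The minimum of $b$ on $[r,t]$ is attained at an end, and $|b(r)-b(t)|\le\beta$. Apply \eqref{eq:tri}.
\end{proof}

The next lemma shows that prominent summits account for the whole loss of norm.

\begin{lem}\label{lem:loss}
Let $a>0$ and let $n$ divide $N$. Then $2\sum_{p:\,\pi(p)\ge a}\pi(p)\ge\Delta_N(x)$, where
\[
\Delta_N(x)=\sum_{0\le i<N/n}\log\|\A^n(T^{in}x)\|-\log\|\A^N(x)\|-\frac Nn\big(2a+\log(Cn)\big)-2\log(2N).
\]
\end{lem}

\begin{proof}
Put $r_i=in$, and let $t_i$ minimize $b$ on $[r_i,r_{i+1}]$. Summing \eqref{eq:tri} over these intervals and using $b(N)\le\log\|\A^N(x)\|$, we get
\begin{equation}\label{eq:desc}
\sum_i\log\|\A^n(T^{in}x)\|-\log\|\A^N(x)\|\le2\sum_i\big(b(r_i)-b(t_i)\big)+\frac Nn\log(Cn).
\end{equation}
Fix $y$, and consider the indices $i$ with $b(t_i)\le y<b(r_i)-a$. The corresponding times $r_i$ lie in distinct components of $\{b>y\}$, and none of these components contains $N$. One of them can contain $0$, but only if $-\log(2N)\le y<0$. Each of the others defines an excursion above $y$, whose summit $p$ satisfies $\pi(p)\ge a$ and $b(p)-\pi(p)\le y<b(p)$. Integrating the number of these indices over $y$ gives
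\[
\sum_i\big(b(r_i)-b(t_i)-a\big)^+\le\sum_{p:\,\pi(p)\ge a}\pi(p)+\log(2N).
\]
Together with \eqref{eq:desc}, this proves the lemma.
\end{proof}

For every $\nu\in\M$, as $N\to\infty$ along multiples of $n$,
\begin{equation}\label{eq:Delta}
\frac1N\int\Delta_N\,d\nu\longrightarrow\lambda^{(n)}(\nu)-\lambda(\nu)-\frac{2a+\log(Cn)}n .
\end{equation}

\section{Proof of Theorems~\ref{thmA} and~\ref{thmB}}\label{sec:AB}

\subsection{Proof of Theorem~\ref{thmA}}
We use (M) and (D) only through Lemma~\ref{lem:wegner}.

The function $(s,\mu)\mapsto h_\mu-\tau\lambda_s(\mu)$ is Borel. So $\E_\tau$ is analytic, being the projection of the Borel set of triples $(s,\mu,(\nu_j))$ that violate semicontinuity. Suppose that it has positive $\tau$-dimensional Hausdorff measure. By Frostman's lemma for analytic sets \cite[Appendix B]{BP}, it carries a probability measure $\eta$ with $\eta(I)\le C|I|^\tau$ for all real intervals $I$. We reach a contradiction by showing that $\eta$-almost no parameter lies in $\E_\tau$.

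Put $L_k=k^2\log2$ and $a_k=(L_k+\log2)/2$. Let $I_k(s)$ be the half-open dyadic interval of length $e^{-L_k}$ containing $s$, and let $\F_k$ be generated by these intervals. For $k$ so large that Lemma~\ref{lem:wegner} applies with $L=L_k$, define
\[
g_k(w)(s)=\frac{\eta(I_{k-1}(s))}{\eta(I_k(s))}\quad\text{if $w$ is $L_k$-folded at some parameter in }I_k(s).
\]
Set $g_k(w)(s)=0$ in all other cases. With respect to $\eta$, the conditional expectation of $g_k(w)$ given $\F_{k-1}$ is at most the number of intervals $I_k$ in which $w$ is folded somewhere. By Lemma~\ref{lem:wegner}, this number is at most $C|w|^2$. Since $L_k$-folded words have length at least $ck^2$, condition \eqref{eq:hyp} holds.

Fix $s$ for which the conclusion of Proposition~\ref{prop:count} holds and all the $\eta(I_k(s))$ are positive. Let $\mu\in\M$ and $0<\vep<\tau$. Take $\mathcal V$ and a large $k_0$ from the proposition. We have $\log(1/\eta(I_k(s)))\ge\tau L_k-C$ and $L_k/(2a_{k+1})\to1$. So there is $k_1\ge k_0$ such that
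\begin{equation}\label{eq:gain}
\log\frac{\eta(I_{k_0-1}(s))}{\eta(I_k(s))}\ge2(\tau-\vep)a_{k+1}\qquad\text{for all }k\ge k_1 .
\end{equation}

Put $a=a_{k_1}$. Given $x$ and $N$, consider the excursions of $\A_s$ and the set
\[
\mathcal W=\big\{(J(p,a_k),k):\ \pi(p)\ge a,\ k\ge k_0,\ a_k\le\pi(p)\big\}.
\]
By Lemma~\ref{lem:exc}, this is a marking of $x|_N$, different summits give different pairs, and each window of level $k$ is $L_k$-folded at $s$. If $a_k\le\pi(p)<a_{k+1}$, then the terms $\log g_j$ of the windows around $p$ telescope to the left side of \eqref{eq:gain}. Hence, by Lemma~\ref{lem:loss},
\[
\Gamma_{k_0}(x|_N)\ge2(\tau-\vep)\sum_{p:\,\pi(p)\ge a}\pi(p)\ge(\tau-\vep)\Delta_N(x).
\]
Here we choose $n$ with $(2a+\log(Cn))/n<\vep$, and $N$ is any multiple of $n$. Proposition~\ref{prop:count} and \eqref{eq:Delta} now give
\[
h_\nu+(\tau-\vep)\big(\lambda_s^{(n)}(\nu)-\lambda_s(\nu)-\vep\big)\le h_\mu+\vep\qquad\text{for every }\nu\in\mathcal V.
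\]
As $\nu\to\mu$, we have $\lambda_s^{(n)}(\nu)\to\lambda_s^{(n)}(\mu)\ge\lambda_s(\mu)$. Therefore
\[
\limsup_{\nu\to\mu}\big(h_\nu-(\tau-\vep)\lambda_s(\nu)\big)\le h_\mu-(\tau-\vep)\lambda_s(\mu)+2\vep .
\]
Since $\lambda_s$ is bounded and $\vep$ is arbitrary, $s\notin\E_\tau$. \qed

\subsection{Proof of Theorem~\ref{thmB}}
We first show that an exponent that drops near an ergodic measure can drop all the way to zero.

\begin{lem}\label{lem:zero}
Let $\A:\Sigma\to\SL$ be continuous and satisfy {\rm(D)}. If $\lambda$ is discontinuous at an ergodic measure $\mu$, then there are periodic measures $\nu_j\to\mu$ with $\lambda(\nu_j)\to0$.
\end{lem}

\begin{proof}
Since $\lambda$ is upper semicontinuous, there is $\kappa>0$ such that $\lambda(\nu)<\lambda(\mu)-4\kappa$ for some measures $\nu$ arbitrarily close to $\mu$. Let $f,\vep,F,\ell$ be as in Lemma~\ref{lem:erg}, with $\ell$ as large as we wish. Put $a=\beta\ell$, and choose $n$ with $(2a+\log(Cn))/n<\kappa$. Choose such a measure $\nu$ so close to $\mu$ that $\int F\,d\nu<\vep$ and $\lambda^{(n)}(\nu)>\lambda(\mu)-\kappa$. By \eqref{eq:Delta}, $\int\Delta_N\,d\nu>2\kappa N$ for some $N$. So there is $x$ with
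\begin{equation}\label{eq:choose}
\Delta_N(x)>\frac{2\kappa}\vep\sum_{j=0}^{N-1}F(T^jx).
\end{equation}

Let $U$ be the union of the excursions $J(p,\pi(p))$ with $\pi(p)\ge a$. For a fixed $y$, those of these summits that satisfy $b(p)-\pi(p)\le y<b(p)$ belong to disjoint excursions above $y$ inside $U$. Each such excursion ends with a position $j$ where $b(j+1)\le y<b(j)$. Integrating over $y$ gives $\sum_{\pi(p)\ge a}\pi(p)\le\beta|U|$. By Lemma~\ref{lem:loss} and \eqref{eq:choose},
\[
\sum_{j\in U}F(T^jx)<\frac{\vep\beta}\kappa|U|.
\]
The set $U$ is a disjoint union of excursions of length at least $a/\beta=\ell$. On one of them, say $J$, the average of $f$ therefore has modulus at most $\vep\beta/\kappa$. The product along $J$ has norm at most $C|J|$, by Lemma~\ref{lem:exc}.

By mixing, the word $x_J$ occurs in a periodic orbit of period $|J|+O(1)$. By (D), the exponent of this orbit is at most $C\log|J|/|J|$. The average of $f$ over it has modulus at most $\vep\beta/\kappa+o(1)$ as $\ell\to\infty$. Since $f$, $\vep$ and $\ell$ are arbitrary, the lemma follows.
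\end{proof}

If $s\notin\E_\tau$ and $\lambda_s$ is discontinuous at an ergodic measure $\mu$, then upper semicontinuity along the measures of Lemma~\ref{lem:zero} gives $0\le h_\mu-\tau\lambda_s(\mu)$. This proves (1).

By Theorem~\ref{thmA}, the set $\bigcap_{0<\tau\le1}\E_\tau$ has Hausdorff dimension zero. Outside it, $h-\tau\lambda_s$ is upper semicontinuous for some $\tau>0$. Then $\nu_n\to\mu$ and $h_{\nu_n}\to h_\mu$ imply $\liminf\lambda_s(\nu_n)\ge\lambda_s(\mu)$, and convergence follows because $\lambda_s$ is upper semicontinuous. If $h_\mu=0$, then $h_{\nu_n}\to h_\mu$ holds automatically, by upper semicontinuity of entropy. This proves (2). \qed

\subsection{Optimality of the constant}

\begin{prop}\label{prop:sharp}
For every $\tau>1$ there is a nonempty open set of one-step $\SL$-cocycles over a full shift for which $h-\tau\lambda$ is not upper semicontinuous.
\end{prop}

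\begin{proof}
Let $K$ be a large integer, and consider the matrices $\mathrm{diag}(K,K^{-1})R_{j\pi/K^2}$ for $0\le j<K^2$. One of these rotations brings any given line within the angle $\pi/(2K^2)$ of the vertical axis. So every tuple $(A_j)$ close enough to this one has three properties: $\|A_j\|\le2K$ for all $j$; the spectral radius of $A_0$ is at least $K/2$; and for every $v$ there is $j$ with $|A_jv|\le2|v|/K$.

Let $v$ be a unit vector along the major axis of the image of the unit disk under $A_0^m$. Choose a word $u$ of length $m$ whose letters, applied in turn to $v$, each multiply the length by at most $2/K$. If $A_u$ is its product, then
\[
\|A_uA_0^m\|\le\|A_0^m\|(2/K)^m+\|A_0^m\|^{-1}(2K)^m\le2\cdot4^m .
\]
So the periodic measures $\nu_m$ of the words $0^mu$ satisfy $\limsup\lambda(\nu_m)\le\log2$. A subsequence converges to $\mu=\frac12(\delta_0+\mu')$, where $\delta_0$ sits on the constant sequence $0$ and $\mu'$ is a limit of empirical measures of the words $u$. Every subword of $u$ of length $j$ has a product of norm at least $(K/2)^j$. Hence $\lambda(\mu)\ge\log(K/2)$, while $h_\mu\le\frac12\log K^2$. Upper semicontinuity would give $-\tau\log2\le\log K-\tau\log(K/2)$, which is false for large $K$.
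\end{proof}

\section{Proof of Theorem~\ref{thmC}}\label{sec:C}

We now destroy a fold by perturbing the cocycle on the cylinder seen at its junction. This works when that cylinder is not seen again nearby. Nearby repetitions are handled separately, since they cost entropy by themselves.

\subsection{The random perturbation}
Put $m_k=(4d)^k$ and, in this section, $L_k=2d\alpha m_k$. The \emph{$k$-block} of $x$ at $p$ is the word $x_{p-m_k}\dots x_{p+m_k}$. For $k\ge1$ and words $u$ of length $2m_k+1$, let $Y_{k,u}$ be independent and uniformly distributed in $[-1,1]^{d\times d}$. Define
\[
X(x)=\sum_{k\ge1}e^{-\alpha m_k}\,Y_{k,\,x_{-m_k}\dots x_{m_k}}.
\]
The $k$th term has $C^\alpha$ norm at most $C(2/e)^{\alpha m_k}$, so the law of $X$ has compact support in $C^\alpha$. Let $\F_k$ be generated by the $Y_{j,u}$ with $j\le k$, and let $X_k$ be the corresponding partial sum.

Fix $\A_0$, an index $1\le i\le d$ and an integer $K\ge2$. Put $\B=(\A_0+X)^{\wedge i}$ and $\B_k=(\A_0+X_k)^{\wedge i}$. These maps are uniformly $\alpha$-H\"older, and
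\begin{equation}\label{eq:tail}
\|\B-\B_k\|_\infty\le Ce^{-\alpha m_{k+1}}=Ce^{-2L_k}.
\end{equation}
It suffices to prove the inequality of Theorem~\ref{thmC} for the top exponent $\lambda=\chi_1+\dots+\chi_i$ of $\B$, almost surely on the event that $\|\B^{\pm1}\|\le K$ everywhere. From now on, constants may depend on $\Sigma$, $d$, $\alpha$, $\A_0$ and $K$.

For each admissible word $w$ fix a point $x^w\in[w]$. Call $w$ \emph{$k$-critical} if there are integers $m_k\le r<p<t\le|w|-m_k$ such that the $k$-block at $p$ differs from the $k$-blocks at all other positions of $[r,t)$ and, along $x^w$,
\begin{equation}\label{eq:crit}
\|\B_k[r,t]\|<7Ke^{-L_k}\,\|\B_k[p+1,t]\|\,\|\B_k[r,p]\|.
\end{equation}
Let $g_k(w)=e^{\alpha m_k}$ if $w$ is $k$-critical, and $g_k(w)=0$ otherwise.

\begin{lem}\label{lem:prob}
The variables $g_k(w)$ satisfy \eqref{eq:hyp}.
\end{lem}

\begin{proof}
They are $\F_k$-measurable, and $k$-critical words have length at least $2m_k\ge k^2$. Fix $r,p,t$ that satisfy the condition on blocks. Let $Y$ be the variable attached to the $k$-block at $p$, and condition on all the other variables. Then $M_1=\B_k[r,p]$ and $M_2=\B_k[p+1,t]$ are fixed. The factor at $p$ is $(Z+e^{-\alpha m_k}Y)^{\wedge i}$, with $Z$ fixed. For suitable unit singular vectors $\xi$ of $M_2$ and $\zeta$ of $M_1$, inequality \eqref{eq:crit} implies
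\[
\big|\langle\xi,(Z+e^{-\alpha m_k}Y)^{\wedge i}\zeta\rangle\big|<7Ke^{-L_k}.
\]
The expression inside the modulus is a polynomial $S(Y)$ of degree at most $d$. Its homogeneous part of degree $i$ is $e^{-i\alpha m_k}\langle\xi,Y^{\wedge i}\zeta\rangle$, which is nonzero because the exterior power is an irreducible representation of $\GL$. By compactness in $(\xi,\zeta)$, the supremum norm of $S$ on the cube satisfies $\|S\|\ge ce^{-d\alpha m_k}$.

A polynomial of degree at most $d$ satisfies $|S|\le\delta\|S\|$ on at most a fraction $C\delta^{1/d}$ of the cube \cite{CW}. So \eqref{eq:crit} has conditional probability at most $Ce^{-L_k/d+\alpha m_k}=Ce^{-\alpha m_k}$. It remains to sum over at most $|w|^3$ triples $(r,p,t)$.
\end{proof}

Fix an outcome for which $\|\B^{\pm1}\|\le K$ and the conclusion of Proposition~\ref{prop:count} holds. Call a position $p$ of $x$ \emph{$k$-repeated} if the $k$-block at $p$ also occurs at some $p'\ne p$ with $|p'-p|\le m_k^2$.

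\begin{lem}\label{lem:transfer}
Let $k$ be large. Suppose that an interval $I$ of length at most $m_k^2$ is $L_k$-folded for $\B$ along $x$ and contains no $k$-repeated position. Then the word $w$ that $x$ spells on the $6dm_k$-neighborhood of $I$ is $k$-critical.
\end{lem}

\begin{proof}
Let $[r,t)\subset I$ be a minimal $L_k$-folded interval, with junction $p$. Adding or removing a factor at an end changes a norm by a factor of at most $K$. So minimality gives
\[
\|\B[j+1,t']\|\,\|\B[r',j]\|\le Ce^{L_k}\|\B[r',t']\|\qquad\text{for }r\le r'\le j<t'\le t .
\]
Let $\B'[\cdot,\cdot]$ denote the products of $\B_k$ along $x^w$, shifted so that the positions match those of $x$. By \eqref{eq:tail} and the inequality $2^{-6d\alpha m_k}\le e^{-2L_k}$, corresponding factors on $I$ differ by at most $Ce^{-2L_k}$.

We claim that $\|\B'[r',t']-\B[r',t']\|\le\frac12\|\B[r',t']\|$ on all subintervals of $[r,t)$. If this holds for shorter intervals, then telescoping gives
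\[
\|\B'[r',t']-\B[r',t']\|\le Ce^{-2L_k}\sum_{j=r'}^{t'-1}\|\B[j+1,t']\|\,\|\B'[r',j]\|\le Cm_k^2e^{-L_k}\|\B[r',t']\|.
\]
This proves the claim by induction when $k$ is large. Consequently
\[
\|\B'[r,t]\|\le\tfrac32Ke^{-L_k}\|\B[p+1,t]\|\,\|\B[r,p]\|\le6Ke^{-L_k}\|\B'[p+1,t]\|\,\|\B'[r,p]\|,
\]
which gives \eqref{eq:crit}. The condition on blocks holds because $p$ is not $k$-repeated.
\end{proof}

\subsection{The loss of exponent}
Given $k_0$, let $\mathcal R(x)\subset\Z$ be the union of the intervals $[p-m_k,p+m_k]$ over all $k\ge k_0$ and all $k$-repeated positions $p$. Put $\delta_{k_0}(\nu)=\nu\{x:0\in\mathcal R(x)\}$.

\begin{prop}\label{prop:lossd}
For all large $k_0$, all $n\ge1$ and all $\nu\in\M$,
\[
\lambda^{(n)}(\nu)-\lambda(\nu)\le C\,\Gamma_{k_0}(\nu)+C\,\delta_{k_0}(\nu)+\frac C{m_{k_0}}+\frac{L_{k_0}}n .
\]
\end{prop}

\begin{proof}
Fix $n'\ge1$, and choose $k_1>k_0$ with $L_{k_1}\ge3n'\log K$. Let $N$ be a multiple of $nn'$, and fix $x$. Let $\ell(p)$ be the length of the component of $\mathcal R(x)\cap[0,N)$ that contains $p$, or $0$ if there is none. A set $S\subset\{1,\dots,N-1\}$ cuts $[0,N)$ into pieces $[r,t)$. Define
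\[
\Phi_k=\max_S\Big\{\sum_{\text{pieces}}\log\|\B[r,t]\|-\sum_{p\in S}\max\big(L_k,\,8d^2\alpha\,\ell(p)\big)\Big\}.
\]
Cutting at the multiples of $n$ that lie outside $\mathcal R(x)$ shows that
\begin{equation}\label{eq:low}
\frac1N\int\Phi_{k_0}\,d\nu\ge\lambda^{(n)}(\nu)-C\delta_{k_0}(\nu)-\frac{L_{k_0}}n .
\end{equation}
By submultiplicativity, for any $S$ the sum over the pieces exceeds $\sum_{j<N/n'}\log\|\B^{n'}(T^{jn'}x)\|$ by at most $3n'(\#S+1)\log K$. By the choice of $k_1$,
\begin{equation}\label{eq:up}
\frac1N\int\Phi_{k_1}\,d\nu\le\lambda^{(n')}(\nu)+\frac{3n'\log K}N .
\end{equation}

Now let $k_0\le k<k_1$, let $S$ be optimal for $\Phi_k$, and put $S'=\{p\in S:\ell(p)<m_k\}$. We have $8d^2\alpha m_k=L_{k+1}$, so only the cuts in $S'$ become more expensive at the next level. Using $S$ as a competitor for $\Phi_{k+1}$ gives
\[
\Phi_k-\Phi_{k+1}\le L_{k+1}\,\#S'.
\]
For $p\in S'$, let $I_p$ be the union of the two pieces adjacent to $p$. It is $L_k$-folded, since removing $p$ from $S$ gives no improvement. Each position lies in at most two of the intervals $I_p$, and they have length at least $cm_k$. Let $n_k$ be the number of components of $\mathcal R(x)\cap[0,N)$ of length at least $m_k$. We discard three kinds of intervals $I_p$:
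\begin{itemize}
\item those that meet one of these components, and hence contain one of its ends (at most $4n_k$);
\item those longer than $m_k^2$ (at most $2N/m_k^2$);
\item those whose $6dm_k$-neighborhood leaves $[0,N)$ (at most $C$).
\end{itemize}
The remaining intervals satisfy the hypotheses of Lemma~\ref{lem:transfer}. Their $6dm_k$-neighborhoods overlap with bounded multiplicity, so a fixed proportion of them are pairwise disjoint. We obtain $M_k$ disjoint windows that carry $k$-critical words, where
\[
\#S'\le C\big(M_k+n_k+N/m_k^2+1\big).
\]
Since $m_k$ grows geometrically, $\sum_km_kn_k\le2|\mathcal R(x)\cap[0,N)|$. Summing over $k$ gives
\begin{equation}\label{eq:sum}
\Phi_{k_0}-\Phi_{k_1}\le C\Big(\sum_{k_0\le k<k_1}m_kM_k+|\mathcal R(x)\cap[0,N)|+\frac N{m_{k_0}}+m_{k_1}\Big).
\end{equation}

To extract a marking, go through the levels in decreasing order. Keep a window if, for each window already kept at a higher level, it is either contained in that window or disjoint from it. Each kept window excludes at most two windows of each lower level. So the numbers $M_k'$ of kept windows satisfy $M_k\le M_k'+2\sum_{j>k}M_j'$, and
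\[
\sum_km_kM_k\le3\sum_km_kM_k'\le\frac3\alpha\,\Gamma_{k_0}(x|_N).
\]
Insert this in \eqref{eq:sum}, integrate, and use \eqref{eq:low} and \eqref{eq:up}. The result follows on letting $N\to\infty$ and then $n'\to\infty$.
\end{proof}

\subsection{Repetitions cost entropy}

\begin{lem}\label{lem:repeat}
Let $\mu$ be ergodic and let $\vep>0$. For all large $k_0$ and all $\nu$ in a neighborhood of $\mu$,
\[
h_\nu+\tfrac14\delta_{k_0}(\nu)\,h_\mu\le h_\mu+\vep .
\]
\end{lem}

\begin{proof}
Write $\mathcal R=\mathcal R^-\cup\mathcal R^+$, according to whether the second occurrence of a block lies to its left or to its right. One of the two parts has density at least $\delta_{k_0}(\nu)/2$. Reversing time exchanges them, so it suffices to treat the case where this part is $\mathcal R^-$.

Choose $Q\in\mathcal Q$ with $h_\mu\le\int\varphi_Q\,d\mu<h_\mu+\vep$. Apply Lemma~\ref{lem:erg} to $f=\varphi_Q-\int\varphi_Q\,d\mu$ to obtain $F$ and $\ell$. Consider measures $\nu$ with $\int\varphi_Q\,d\nu<h_\mu+\vep$ and $\int F\,d\nu<\vep$, and take $m_{k_0}\ge\ell$.

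Fix $k_1>k_0$. In a word $w$ of length $N$, consider the $k$-blocks with $k_0\le k\le k_1$ that have a copy inside $w$ shifted to the left by between $1$ and $m_k^2$ positions. Choose a disjoint subfamily whose union $U(w)$ covers at least half of their union. Record the list of its positions, levels and shifts.

Give each list of disjoint blocks the weight $\prod m_k^{-3}$, with one factor for each block. If $k_0$ is large, every list has weight at least $e^{-\vep N}$, while the total weight is at most $(1+\sum_{k\ge k_0}m_k^{-1})^N\le e^{\vep N}$. So there are at most $e^{2\vep N}$ lists. Given the list, each letter in $U(w)$ is determined by the earlier letters. Therefore
\[
\sum_{|w|=N}\ \prod_{j\notin U(w)}Q(w_j\mid w_0\dots w_{j-1})\le e^{2\vep N}.
\]
By \eqref{eq:gibbs} and then Lemma~\ref{lem:erg},
\begin{align*}
H_N(\nu)&\le N\int\varphi_Q\,d\nu-\int\sum_{j\in U(x|_N)}\varphi_Q(T^jx)\,d\nu+2\vep N+O(1)\\
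&\le N(h_\mu+4\vep)-h_\mu\int|U(x|_N)|\,d\nu+O(1).
\end{align*}
Divide by $N$, and let $N\to\infty$ and then $k_1\to\infty$. In the limit, the mean density of $U$ is at least half that of $\mathcal R^-$. This gives the lemma with $4\vep$ in place of $\vep$.
\end{proof}

\subsection{End of the proof}
Let $\mu$ be ergodic and let $\vep>0$. Choose $k_0$ large enough for Propositions~\ref{prop:count} and~\ref{prop:lossd} and for Lemma~\ref{lem:repeat}, and such that $1/m_{k_0}<\vep$. Then choose $n$ with $L_{k_0}/n<\vep$. For $\nu$ close to $\mu$, we have $\lambda^{(n)}(\nu)>\lambda(\mu)-\vep$, and both $\Gamma_{k_0}(\nu)$ and $\frac14\delta_{k_0}(\nu)h_\mu$ are at most $h_\mu-h_\nu+\vep$. Since $h_\mu\le h_{\rm top}(T)$, Proposition~\ref{prop:lossd} yields
\[
h_\mu\big(\lambda(\mu)-\lambda(\nu)\big)\le C(h_\mu-h_\nu+2\vep),
\]
with $C$ independent of $\mu$ and $\vep$. The opposite difference is controlled by upper semicontinuity of $\lambda$. Letting $\vep\to0$ proves the required inequality for $\chi_1+\dots+\chi_i$. Taking differences over $i$ completes the proof. \qed

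\section{Equilibrium states, impurities and Schr\"odinger operators}\label{sec:app}

\subsection{Proof of Theorem~\ref{thmD}}
Apply Theorem~\ref{thmA} with $\tau=1$ to the family $R_\theta\A/\sqrt{\det\A}$, whose exponent is $\lambda=(\chi_1-\chi_2)/2$. We have
\begin{equation}\label{eq:split}
h_\mu+\langle q,\vec\chi(\mu)\rangle=\big(h_\mu-\lambda(\mu)\big)+(1+q_1-q_2)\lambda(\mu)+\frac{q_1+q_2}2\int\log\det\A\,d\mu .
\end{equation}
If $\theta\notin\E_1$ and $q_1-q_2\ge-1$, then all three terms are upper semicontinuous. An affine upper semicontinuous function on $\M$ attains its maximum at an extreme point, that is, at an ergodic measure. This proves (1).

For (2), choose $\nu_j$ with $\vec\chi(\nu_j)=\vec\alpha$ and $h_{\nu_j}+\langle q,\vec\alpha\rangle\to P(q)$. We may assume that $\nu_j\to\mu$. Then $\lambda(\mu)\ge(\alpha_1-\alpha_2)/2$. If this inequality were strict, \eqref{eq:split} would give $h_\mu+\langle q,\vec\chi(\mu)\rangle>P(q)$, which is impossible. So $\vec\chi(\mu)=\vec\alpha$, and $h_\mu\ge\lim h_{\nu_j}$ shows that $\mu$ attains the supremum.

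The exponent vector of any maximizer in \eqref{eq:P} is a subgradient of $P$ at $q$. If $P$ is differentiable at $q$, all maximizers therefore have the exponent vector $\vec\alpha$. An ergodic maximizer then gives full mass to $E(\vec\alpha)$, and its entropy is $P(q)-\langle q,\vec\alpha\rangle=h_{\rm top}(E(\vec\alpha))$. \qed

\subsection{Proof of Theorem~\ref{thmE}}
The one-step family $(H,R_\theta B)$ satisfies (D) and the first half of (M). We check that Lemma~\ref{lem:wegner} still holds for it.

Let a word be $L$-folded at a junction inside a maximal run of factors $H$. Up to sign, $H$ is conjugate to a positive diagonal matrix $\Lambda$. For any invertible $M'$ and $M''$, the function
\[
j\longmapsto\log\|\Lambda^jM'\|+\log\|M''\Lambda^{-j}\|
\]
is convex. So the word is $(L-C)$-folded at one of the two ends of the run. For large $L$, this end cannot be an end of the word. We may therefore assume that the junction is adjacent to a factor $R_\theta B$.

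In the notation of Lemma~\ref{lem:wegner}, this gives either $\partial_\theta\arg(M_1e)\ge1$ or $\partial_\theta\arg(M_2^{-1}e')\le-\|B\|^{-2}$. Hence $\vartheta'\ge c$, and the rest of that proof is unchanged. Consequently Theorem~\ref{thmA} and Theorem~\ref{thmB}(2) hold for this family.

Outside a set of $\theta$ of Hausdorff dimension zero, the exponent is thus continuous at the Dirac measure on the fixed point of the letter $H$, where it equals $\log\rho$. The sets of invariant measures that give the letter $R$ frequency at most $\delta$ form a basis of neighborhoods of this measure. A periodic orbit of period $n$ whose product has spectral radius $\rho'$ has exponent $\frac1n\log\rho'$. This proves the first assertion, and the second follows from Fubini's theorem. \qed

\begin{rem}\label{rem:baire}
Take $B=\mathrm{Id}$. For a dense set of $\theta$, some power $R_\theta^j$ sends the expanding direction of $H$ to the contracting one, and then $\|H^nR_\theta^jH^n\|$ is bounded in $n$. So for each $\delta>0$ there is an open and dense set of $\theta$ for which some product, of some length $n$, has at most $\delta n$ factors $R_\theta$ and norm less than $e^{\delta n}$. Hence a Baire generic angle does not resist impurities.
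\end{rem}

\subsection{Proof of Theorem~\ref{thmF}}
Over the full shift $V^\Z$, consider the transfer matrices
\[
\A_E(x)=\begin{pmatrix}E-x_0&-1\\1&0\end{pmatrix},
\]
with $E$ in a compact interval containing $\sigma(X)$. We have $\partial_E\arg(\A_E(x)v)=-v_1^2/|\A_E(x)v|^2$, and the first coordinates of $v$ and $\A_E(x)v$ cannot both vanish. So this is a monotone family in the parameter $s=-E$. As in \cite{Lenz,DL}, we use two classical facts.
\begin{itemize}
\item[(i)] If $\liminf_n\frac1n\min_{x\in X}\log\|\A_E^n(x)\|>0$, then the cocycle is uniformly hyperbolic over $X$ \cite{Yoc}, and $E\notin\sigma(X)$ \cite{Joh}.
\item[(ii)] If $\mu$ is an ergodic measure on $V^\Z$ that is not carried by a periodic orbit, then $\{E:L(\mu,E)=0\}$ has zero Lebesgue measure \cite{Kot}.
\end{itemize}

Let $E\in\sigma(X)$ with $-E\notin\E_1$. By (i), there are words of $X$ of lengths $n_j\to\infty$ whose products have norm $e^{o(n_j)}$. Repeating them periodically gives measures $\nu_j$ on $V^\Z$ with zero entropy and $L(\nu_j,E)\to0$. Any limit $\mu$ of these measures is carried by $X$, and Theorem~\ref{thmA} gives $h_\mu-L(\mu,E)\ge0$. The same inequality then holds for some ergodic component of $\mu$. This proves the first assertion.

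If $X$ has zero entropy, it follows that almost every $E\in\sigma(X)$ satisfies $L(\mu,E)=0$ for some ergodic measure $\mu$ on $X$. If there are only countably many such measures and none is periodic, then (ii) shows that these energies form a null set. \qed

\end{document}
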